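\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[2]{\smallskip\noindent{\bf step #1} #2.\par}
\def\pa{\partial}
\def\db{\bar\partial}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\l{\lambda}
\def\th{\theta}
\def\CC{\mathcal C}
\def\EE{\mathcal E}
\def\les{\lesssim}

\title[Generic blow up for the harmonic heat flow]{Generic blow up and non corotational stability for the energy critical harmonic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the harmonic heat flow from $\R^2$ into a compact surface of revolution. Rapha\"el and Schweyer found an open set of 1-corotational data near the ground state which blow up at the speed $(T-t)/|\log(T-t)|^2$. We prove that finite time blow up at this speed occurs for an open and \emph{dense} set of data in every nontrivial corotational class, with no restriction on the energy. We also prove that it persists under all perturbations which are small in the energy norm and keep \emph{a single reflection symmetry}. The proof derives the nonlocal law of the scaling parameter from a priori bounds on the antiholomorphic derivative of the map.
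\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Let $M\subset\R^3$ be a smooth compact surface of revolution with metric $du^2+g(u)^2d\vartheta^2$, $0\le u\le\pi$, where
\be\label{H}
g\in\CC^\infty(\R)\text{ is odd and $2\pi$ periodic},\quad g>0\text{ on }(0,\pi),\quad g'(0)=-g'(\pi)=1.
\ee
We study the harmonic heat flow
\be\label{flow}
\pa_tv=\mathbb P_{T_vM}\Delta v,\qquad v(0)=v_0:\R^2\to M,
\ee
where $\mathbb P_{T_vM}$ is the tangential projection. It is the gradient flow of the Dirichlet energy, which is scale invariant in dimension two. By Struwe \cite{S}, a finite energy solution stays smooth until a harmonic sphere bubbles off. Chang, Ding and Ye \cite{CDY} showed that this can happen in finite time. We ask which data blow up, and at what speed.

\subsection{Corotational flows}

A 1-corotational map sends $re^{i\vartheta}$ to the point of $M$ with coordinates $(u(r),\vartheta)$. The flow and the energy become
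\be\label{eq}
\pa_tu=\pa_r^2u+\frac{\pa_ru}r-\frac{f(u)}{r^2},\quad f=gg',\qquad E(u)=\int_0^\infty\Big[(\pa_ru)^2+\frac{g(u)^2}{r^2}\Big]r\,dr.
\ee
The ground state $Q$ solves $yQ'=g(Q)$, with $Q(0)=0$ and $\pi-Q(y)\sim2/y$ at infinity. The finite energy functions which vanish at the origin split into the classes
$$\EE_n=nQ+\mathcal H,\quad n\in\mathbb Z,\qquad\|\varphi\|_{\mathcal H}^2=\int_0^\infty\Big[(\pa_r\varphi)^2+\frac{\varphi^2}{r^2}\Big]r\,dr.$$
We identify them with the corresponding maps.

Van den Berg, Hulshof and King \cite{BHK} predicted that the generic blow up speed is $\l(t)\sim(T-t)/|\log(T-t)|^2$. Angenent, Hulshof and Matano \cite{AHM} obtained $\l=o(T-t)$ for a class of solutions on the disc. Rapha\"el and Schweyer \cite{RS1} proved the predicted law, for every $g$ as in \eqref{H}, on a set of well prepared corotational data near $Q$ which is open in $\dot H^1\cap\dot H^4$. They constructed a discrete sequence of other speeds in \cite{RS2}.

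More is known for the round sphere. Blow up occurs at energies arbitrarily close to $E(Q)$ \cite{GGT}. Corotational solutions decompose into bubbles \cite{JL}, and there is at most one bubble \cite{H,K}, so that all data in $\EE_n$ blow up when $|n|\ge2$ \cite{K}. Global solutions in $\EE_1$ are constructed in \cite{WZZ}. Without symmetry, D\'avila, del Pino and Wei \cite{DPW} built solutions on bounded domains which blow up at the speed of \cite{RS1}, and proved their stability up to codimension one in the case of one blow up point. For almost holomorphic flows into nonnegatively curved K\"ahler targets, Song and Waldron \cite{SW} proved $\l=O(T-t)$. He, Li and Song \cite{HLS} gained a factor $|\log(T-t)|^{-1/2}$ and showed that the asymptotic profile is in $H^2$.

\subsection{Statement of the result}

Let $\mathcal R$ be the reflection $\vartheta\mapsto-\vartheta$ of $M$, and
$$\mathcal X=\{v:\R^2\to M,\ \ \nabla v\in L^2,\ \ v(x_1,-x_2)=\mathcal Rv(x_1,x_2)\}.$$
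We equip $\mathcal X$ with the energy distance $\|\nabla(v-\tilde v)\|_{L^2(\R^2)}+\|v-\tilde v\|_{L^2(|x|\le1)}$. It contains all the classes $\EE_n$.

\begin{theorem}[Generic and stable blow up]\label{main}
Let $g$ satisfy \eqref{H}. There is an open set $\mathcal O\subset\mathcal X$ such that
$$\mathcal O\cap\EE_n\ \text{ is dense in }\EE_n\ \text{ for every }n\ne0,$$
and such that for all $v_0\in\mathcal O$ the solution of \eqref{flow} blows up at a finite time $T$ and at a single point $x_0$, in the following way.

\noindent{\em(i) Concentration of one bubble}: there are a least energy harmonic sphere $\mathcal Q^*$, a finite energy map $v^*$, and $\CC^1$ parameters $\l(t)>0$, $\xi(t)\to x_0$ such that
\be\label{conv}
\lim_{t\to T}\Big\|v(t,x)-\mathcal Q^*\Big(\frac{x-\xi(t)}{\l(t)}\Big)-v^*(x)\Big\|_{\dot H^1}=0.
\ee
For corotational data, $\xi=0$ and $\mathcal Q^*$ is the map generated by $\pm Q$.

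\noindent{\em(ii) Blow up speed}: for some $c(v_0)>0$,
\be\label{law}
\l(t)=c(v_0)\frac{T-t}{|\log(T-t)|^2}\left[1+O\Big(\frac{\log|\log(T-t)|}{|\log(T-t)|}\Big)\right].
\ee
{\em(iii) Regularity of the profile}: $v^*\in\dot H^2$, and near $x_0$,
\be\label{reg}
|\nabla^2v^*(x)|\les|x-x_0|^{-1}\big|\log|x-x_0|\big|^{-2}.
\ee
\end{theorem}

\noindent{\it Comments on the result.}

{\it1. Comparison with \cite{RS1}.} The open set of \cite{RS1} is enlarged in two directions. Inside the corotational class it becomes dense, at all energies. Thus blow up itself, and not only its speed, is generic in $\EE_1$. Outside that class it becomes open under perturbations with no rotational symmetry, for which the blow up point and its image in $M$ both move. No sign is assumed for the curvature of $M$.

{\it2. On the density.} It fails for $n=0$, since small data are global. The exceptional set is not empty, as it contains $Q$ and the solutions of \cite{RS2} with other speeds. Our perturbations of $u_0$ belong to $\CC_c^\infty(0,\infty)$ and are small in $\dot H^1\cap\dot H^4$ as well. They may however be supported far away. This is to be expected: for the round sphere, $Q$ is stable under small perturbations decaying like $|x|^{-a}$, $a>1$ \cite{DV}.

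{\it3. On the symmetry.} Corotational maps commute with all of $O(2)$, and we keep one reflection. When only the rotations are kept, blow up is predicted to have codimension one \cite{RS1,BW}, so the reflection should not be removable. We do not prove this, and we do not address density among non corotational maps.

{\it4. Method.} We use no approximate blow up profile. In section \ref{smod} we derive a nonlocal equation for $\l$, of the kind found in \cite{BHK,DPW}, from crude a priori bounds. The reflection makes the parameters real, and the positivity of $\l$ then traps the solution in the regime \eqref{law}. The a priori bounds come from the antiholomorphic derivative, in the spirit of \cite{T,SW}. Density is proved in section \ref{scorot}, where we use the comparison principle. Stability is proved in section \ref{strap}, without it.

\smallskip
\noindent{\bf Notations.} We write $z=x_1+ix_2$ and $\CC_R(t,x)=[t-R^2,t]\times\overline{B_R(x)}$, and we omit $x$, or $(t,x)$, when it is $0$. In estimates, $A\sim B$ means $A\les B\les A$. All constants may depend on $g$.

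\section{The antiholomorphic derivative}

\subsection{The Cauchy problem}

We use the following standard facts. See \cite{S,LW} for the first two; the third is scalar parabolic theory \cite{LSU}.

(F1) A finite energy datum generates a unique maximal solution, smooth on $(0,T)\times\R^2$. If $T<\infty$, then $\|\nabla v(t)\|_{L^\infty}$ is unbounded as $t\to T$. For $\chi=1$ or a cut off function,
\be\label{en}
\frac d{dt}\int|\nabla v|^2\chi^2=-2\int|\pa_tv|^2\chi^2+O\Big(\int|\pa_tv||\nabla v|\chi|\nabla\chi|\Big).
\ee
If the data converge in the energy distance, then $\liminf T_n\ge T$. The solutions converge in $\CC^\infty_{loc}((0,T)\times\R^2)$, and in the energy distance at each $t<T$.

(F2) There is $\e_0>0$ such that if a smooth solution on $\CC_R$ has energy at most $\e_0$ in $B_R$ at all times, then $R^{2j}|\nabla^jv|^2\les_jR^{-2}\iint_{\CC_R}|\nabla v|^2$ on $\CC_{R/2}$, for $j\ge1$.

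(F3) The classes $\EE_n$ are preserved, and $u$ is bounded in terms of its energy. The function $V=u/r$ is a smooth radial solution on $\R^4$ of
\be\label{4d}
\pa_tV=\Delta_{\R^4}V+r^{-3}\big(rV-f(rV)\big).
\ee
Interior estimates give $|\pa_r^i\pa_t^ju|\les\min(r,\sqrt t)^{-i-2j}$. Ordered data give ordered solutions. If $\tilde u_0\ge u_0+\e\varphi$, with $\e>0$ and $0\le\varphi\in\CC_c^\infty(0,\infty)$ nonzero, then
\be\label{sep}
\tilde u(t,r)\ge u(t,r)+\e\psi(t,r),
\ee
where $\psi(t,\cdot)\ge0$ is continuous, nonzero, and depends only on $\varphi$. Indeed, $\tilde u-u$ is a supersolution of $\pa_t-\Delta+C$ on an interval where $\varphi>0$, and one compares with the first Dirichlet mode.

\subsection{The conformal coordinate}

The function $(1+g')/g-\cot(u/2)$ is smooth, odd and $2\pi$ periodic. Hence there is a smooth, even, $2\pi$ periodic function $h$ with
\be\label{h}
gh'=(1+g')h,\qquad h(\pi)=2,\qquad h(u)\sim\sin^2(u/2).
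\ee
For the round sphere, $h=1-\cos u$. We have $(g/h)'=-1/h$ and $(g/h)(Q(y))=1/y$. The coordinate $w=(g/h)(u)e^{-i\vartheta}$ identifies $M$ with the Riemann sphere with metric $h^2|dw|^2$. The reflection is $w\mapsto\bar w$, and $Q(r/\l)$ is the map $w=\l/z$. The flow reads
\be\label{w}
\pa_tw=4w_{z\bar z}+4\pa_w(\log h^2)\,w_zw_{\bar z}.
\ee
Differentiating, we see that $w_{\bar z}$ solves a linear homogeneous parabolic equation. The same holds in the chart $1/w$.

Let $|\db v|=h|w_{\bar z}|$. Then $|\nabla v|^2=4|\db v|^2+2J$, where $J$ is the Jacobian, and an integration by parts gives
\be\label{enb}
\frac d{dt}\int4|\db v|^2\chi^2=-2\int|\pa_tv|^2\chi^2+O\Big(\int|\pa_tv||\db v|\chi|\nabla\chi|\Big).
\ee
Given $w_0\in\mathbb C$, consider the forms and functions
$$\alpha_j=(\bar w-\bar w_0)^jh^2dw,\qquad q_j=\alpha_j(\pa_{\bar z}v)=(\bar w-\bar w_0)^jh^2w_{\bar z},\qquad j=0,1,2.$$
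The $\alpha_j$ are dual to a basis of holomorphic vector fields. They are therefore smooth on $M$ and have no common zero, so that $\sum|q_j|\sim|\db v|$. Moreover $\alpha_0$ vanishes at $w=\infty$. From \eqref{w},
\be\label{div}
\alpha_j(\pa_tv)=4\pa_zq_j-4\pa_{\bar w}\big[(\bar w-\bar w_0)^jh^2\big]|w_{\bar z}|^2=4\pa_zq_j+O(|\db v|^2).
\ee
The last bound holds because $d\alpha_j$ is a smooth 2-form.

\subsection{A Morrey bound}

\begin{lemma}[Decay of the antiholomorphic energy]\label{morrey}
Let $E_0,\delta_1>0$. There are $\e,C>0$ with the following property. If a smooth solution on $\CC_1$ satisfies $\int_{B_1}|\nabla v|^2\le E_0$ and $\int_{B_1}|\db v|^2\le\e$ at all times, then
\be\label{mor}
\sup_{-R^2\le t\le0}\int_{B_R}|\db v|^2+\iint_{\CC_R}|\pa_tv|^2\le CR^{2-2\delta_1},\qquad0<R\le\tfrac12.
\ee
\end{lemma}

\begin{proof}
Let $N(R)=R^{-4}\iint_{\CC_R}|\db v|^2$. By \eqref{enb}, the left side of \eqref{mor} is $O(R^2N(2R))$.

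\step1{One scale}
We claim that there is $C_1=C_1(g)$ such that, for each $\kappa\in(0,1/4)$ and for $\e$ small enough depending on $\kappa$ and $E_0$,
\be\label{one}
\int_{B_1\setminus B_\e}|\nabla v(0)|^2\le\e\quad\Longrightarrow\quad N(\kappa)\le C_1N(1).
\ee
Take solutions $v_n$ satisfying the hypotheses with $\e_n\to0$ and $N_n(1)>0$. Let $F_n=(q_0,q_1,q_2)/\sqrt{N_n(1)}$, with $w_0=0$. By \eqref{enb}, on $\CC_{3/4}$,
$$\sup_t\int|\db v_n|^2+\iint|\pa_tv_n|^2\les N_n(1)\to0.$$
We combine this with \eqref{div}, with $\|\nabla(\chi q_j)\|_{L^2}=2\|\pa_z(\chi q_j)\|_{L^2}$, and with the Sobolev inequality
$$\int\chi^2|q_j|^4\les\int_{B_1}|q_j|^2\int\big(\chi^2|\nabla q_j|^2+|\nabla\chi|^2|q_j|^2\big).$$
The quartic term is absorbed since $\e_n\to0$. So $F_n$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on $\CC_{1/2}$, and hence in $L^4$.

By \eqref{en} and (F2), a subsequence of $v_n$ converges smoothly to a constant away from $x=0$. The linear equation for $w_{\bar z}$ shows that $F_n$ subconverges there to a solution $F$ of the heat equation. The $L^4$ bound makes the convergence strong in $L^2(\CC_{1/2})$. Since $F\in L^2_tH^1_x$ and a point of $\R^2$ has zero capacity, $F$ solves the heat equation across $x=0$. Therefore
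$$\limsup\frac{N_n(\kappa)}{N_n(1)}\les\sup_{\CC_{1/4}}|F|^2\les\iint_{\CC_{1/2}}|F|^2\les1,$$
with constants independent of $\kappa$. This proves \eqref{one}.

\step2{Iteration}
Fix $\kappa$ with $C_1\le\kappa^{-2\delta_1}$, and apply \eqref{one} at the scales $\kappa^i$. The annuli $B_{\kappa^i}\setminus B_{\e\kappa^i}$ have bounded overlap, so the hypothesis fails for a bounded number of $i$. For these we use $N(\kappa^{i+1})\le\kappa^{-4}N(\kappa^i)$. Hence $N(R)\les R^{-2\delta_1}$.
\end{proof}

\section{The law of the scaling parameter}\label{smod}

\subsection{Setting}

Let $\nu=1/10$, and let $\delta>0$ be a small universal constant. Let $t_0<t_*\le T\le t_0+\frac12$. We consider a smooth solution on $[t_0,t_*)$, two \emph{real} $\CC^1$ functions $\xi$ and $\l>0$, and a constant $w_0\in\mathbb C$ with $|w_0|\le2$. Let $W$ be the map into $M$ with coordinate $w_0+\l/(z-\xi)$, and put
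$$\th=T-t,\quad r=|z-\xi|,\quad r_\l=r+\l,\quad d=r+\sqrt\th,\quad D=\mathrm{dist}_M(v,W).$$
We assume that $\l(t)\to T-t_*$ as $t\to t_*$. For $r\le r_0$, we assume that $D$ is less than half the injectivity radius of $M$ and that
\be\label{M}
\begin{gathered}
\frac\l\th+|\l_t|+|\xi_t|+|\db v|+r_\l|\pa_tv|\le K\th^{-\delta},\\
D\le K\th^{-\delta}\min\Big(d,\frac r{\th^2}\Big),\qquad|\nabla v|\le K\th^{-\delta}\Big(\frac\l{r_\l^2}+\frac d{r_\l}\Big).
\end{gathered}
\ee
If $t_*=T$, then $T$ is the blow up time. The case $t_*<T$ serves the bootstrap of section \ref{strap}.

\begin{proposition}[Trapping and sharp speed]\label{trap}
There is $\th_1>0$, depending only on $K$, $r_0$ and a lower bound for $T-t_0$, with the following property. Assume $\l\ge\th^{1+\nu/2}$ at some time $t_1<t_*$ with $T-t_1\le\th_1$. Then $\l\ge\th^{1+\nu}$ on $[t_1,t_*)$. If moreover $t_*=T$, then \eqref{law} holds.
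\end{proposition}

\subsection{The modulation equation}

\begin{lemma}[Nonlocal law]\label{nonlocal}
There are $a_0,a_1=O(1)$ such that for $(t_0+T)/2\le s<t_*$ and $\sigma_0=(T-s)^{5/4}$,
\be\label{nl}
\l(s)\Big(\log\frac{\sigma_0}{\l(s)^2}+O(1)\Big)+\int_{t_0}^{s-\sigma_0}\frac{\l(t)}{s-t}dt=a_0+a_1(T-s)+O\big((T-s)^{1+\nu}\big).
\ee
The constants depend only on $K$, $r_0$ and a lower bound for $T-t_0$.
\end{lemma}

\begin{proof}
We write $A\preceq B$ for $|A|\les\th^{-C\delta}B$, with $C$ universal. Logarithms of $\th$ are absorbed in this notation.

\step1{Equation for the remainder}
Let $b_j$ be the integral of $\alpha_j$ along the minimizing geodesic from $W$ to $v$. It is a smooth function of the two end points. It vanishes on the diagonal, where its differential is $(-\alpha_j,\alpha_j)$. So $|b_j|\les D$, and for every real derivative $\pa$,
$$\pa b_j=\alpha_j(\pa v)-\alpha_j(\pa W)+O\big(D(|\pa v|+|\pa W|)\big).$$
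The map $W$ is holomorphic, with $|\nabla W|\les\l/r_\l^2$ and $\pa_tW\preceq1/r_\l$. Thus \eqref{div} and \eqref{M} give
\be\label{b}
\pa_tb_j+\alpha_j(\pa_tW)=4\pa_zq_j+R_1,\qquad q_j=\pa_{\bar z}b_j+R_2,
\ee
with $R_1\preceq1+D/r$ and $R_2\preceq\l D/r^2+d^2/r$.

Let $y=(z-\xi)/\l$, and let $H(y)$ be the value of $h^2$ at $w=w_0+1/y$. Then $H=O(|y|^4)$ at $0$, and $H=H_\infty+O(1/|y|)$ at infinity, with $H_\infty\sim1$. We have
\be\label{Wt}
\alpha_j(\pa_tW)=\frac{H(y)}{\l\bar y^j}\Big(\frac{\l_t}y+\frac{\xi_t}{y^2}\Big).
\ee

\step2{Law for $\xi$}
Let $R=\l\th^{-1/8}$, and let $\chi$ be a cut off equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. We may assume $2R\le r_0$, after multiplying $R$ by a fixed small constant. Test the first equation of \eqref{b} for $j=2$ with $\chi/\l$. On the support of $\chi$ we have $D\preceq\sqrt\th$ and $\pa_t(\chi/\l)\preceq\l^{-2}$. On that of $\nabla\chi$ we have $q_2\preceq(\l/R+\sqrt\th)^2\preceq\th^{1/4}$, since $\alpha_2$ vanishes to second order at $w_0$. Hence
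$$\int b_2\frac\chi\l\preceq\l\th^{\frac14},\quad\int b_2\,\pa_t\frac\chi\l\preceq\th^{\frac14},\quad\int q_2\frac{\pa_z\chi}\l\preceq\th^{\frac18},\quad\int R_1\frac\chi\l\preceq\th^{\frac38}.$$
By \eqref{Wt}, up to an error $\preceq\th^{1/8}$, the remaining term equals
$$\l_t\int\frac{H}{y\bar y^2}dy+\xi_t\int\frac H{|y|^4}dy.$$
The two integrals are constants, and the second is the area of $M$. Taking real parts,
\be\label{xi}
\frac d{dt}(\xi+\beta_1)\preceq\th^{1/8}\quad\text{for some function }\beta_1(t)=O(\l(t)).
\ee

\step3{Law for $\l$}
Let $s\le T$ and $\sigma=s-t$, with $\th^{5/4}/4\le\sigma\le\th$. Put
$$\zeta=e^{-r^2/4\sigma},\qquad\psi=\frac\zeta{\bar z-\xi},\qquad I(t,s)=\int b_0\psi.$$
A fixed cut off in $r\le r_0$ is understood. It produces errors $O(e^{-c/\sigma})$, which we do not write. Since $w(t,\xi)=\infty$, both $q_0$ and $b_0$ vanish at $\xi$, and the pole of $\psi$ gives no contribution when we integrate by parts. Thus
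$$4\int\psi\,\pa_zq_0=\frac1\sigma\int q_0\zeta=\int b_0\frac{z-\xi}{4\sigma^2}\zeta+\frac1\sigma\int R_2\zeta.$$
The first term on the right is $\int b_0\pa_\sigma\psi$, and it cancels in $\pa_tI$. We obtain
\be\label{I}
\pa_tI+\int\alpha_0(\pa_tW)\psi=\int R_1\psi+\frac1\sigma\int R_2\zeta-\xi_t\int b_0\,\pa_{x_1}\psi.
\ee
By \eqref{M}, $\int D\zeta r^{-2}\preceq\sqrt\th$. So the right side of \eqref{I} is $\preceq\sqrt\th+\th^{3/2}/\sigma\preceq\th^{1/4}$. By \eqref{Wt}, there are bounded constants $c_1,c_2$ such that
$$\int\alpha_0(\pa_tW)\psi=\pi H_\infty\Big[\l_t\log\frac\sigma{\l^2}+c_1\l_t+c_2\xi_t\Big]+O\Big((|\l_t|+|\xi_t|)\frac\l{\sqrt\sigma}\Big).$$
All these errors depend on $s$ only through the Gaussian and $\sigma$, so each $s$ derivative costs a factor $1/\sigma$. We take real parts and eliminate $\xi_t$ with \eqref{xi}. For $\delta$ small this gives
\be\label{I2}
\pa_t\Big[\frac{\mathrm{Re}\,I(t,s)}{\pi H_\infty}+\l\log\frac{s-t}{\l^2}+\beta(t)\Big]+\frac\l{s-t}=\mathcal F(t,s),
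\ee
where $\beta=O(\l)$ and $|\pa_s^k\mathcal F|\les\th^\nu\sigma^{-k}$ for $k\le2$. Also $\pa_s^kI\preceq\sqrt{\th\sigma}\,\sigma^{-k}$.

\step4{Integration in time}
Integrate \eqref{I2} over $t_0\le t\le s-\sigma_0$. At $t_0$, the bracket is a function of $s$ with bounded $\CC^2$ norm. At $s-\sigma_0$ we have $I\preceq(T-s)^{9/8}$. The bound on $\l_t$ allows us to replace $\l(s-\sigma_0)$ by $\l(s)$, at a cost $O((T-s)^{1+\nu})$.

It remains to treat $\int\mathcal F\,dt$. The range $\th\le2(T-s)$ contributes $O((T-s)^{1+\nu})$. For $\th\ge2(T-s)$,
$$\mathcal F(t,s)=\mathcal F(t,T)-(T-s)\pa_s\mathcal F(t,T)+O\big((T-s)^2\th^{\nu-2}\big).$$
The first two coefficients are integrable on $(t_0,t_*)$. Extending their integrals to this interval, and integrating the remainder, again costs $O((T-s)^{1+\nu})$. This proves \eqref{nl}.
\end{proof}

\subsection{Proof of Proposition \ref{trap}}

\step1{Logarithmic time}
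Let $\tau=-\log\th$ and $\mu=\l/\th\le Ke^{\delta\tau}$, and let $\tau_0$ correspond to $t_0$. In \eqref{nl} we expand
$$\frac1{s-t}=\frac1{T-t}+\frac{T-s}{(T-t)^2}+\frac{(T-s)^2}{(T-t)^2(s-t)}$$
and divide by $T-s$. We obtain
\be\label{mu}
\mu\Big(\frac34\tau-2\log\mu+O(1)\Big)+\mathcal K\mu=A+B+O(e^{-\nu\tau}),
\ee
where
$$A=a_1-\int_{\tau_0}^\tau\mu\,d\tau',\qquad B=e^\tau\Big(a_0-\int_{\tau_0}^\tau\mu e^{-\tau'}d\tau'\Big),$$
$$\mathcal K\mu(\tau)=\int_{\tau_0}^{\tau-\log(1+e^{-\tau/4})}\frac{\mu(\tau')}{e^{\tau-\tau'}-1}d\tau'.$$
The kernel of $\mathcal K$ is positive and has mass $\tau/4+O(1)$.

We claim that $B\ge0$. The function $e^{-\tau}B$ decreases. If $t_*=T$, it tends to $0$ by \eqref{mu}. If $t_*<T$, then $\mu=1$ at $t_*$, while $A\le a_1=O(1)$. So \eqref{mu} gives $B>0$ at $t_*$ when $\th_1$ is small. The claim follows in both cases.

\step2{Trapping}
Let $Z=A+B$ and $Y=\max(Z,e^{-\nu\tau/2})$. For $\tau$ larger than a uniform constant $\bar\tau$, the factor of $\mu$ in \eqref{mu} exceeds $2\tau/3$. Since $\mathcal K\mu\ge0$,
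\be\label{Y}
\mu\le\frac{2Y}\tau,\qquad Z_\tau=B-2\mu\ge-\frac{4Y}\tau.
\ee
Taking $\bar\tau>8/\nu$, we see that $e^{\nu\tau/2}Y$ is nondecreasing. Thus $\mu(\tau')\le2e^{\nu(\tau-\tau')/2}Y(\tau)/\tau'$ for $\bar\tau\le\tau'\le\tau$, and for large $\tau$,
$$\mathcal K\mu\le\frac{2Y}\tau\Big(\frac\tau4+O(1)\Big)+O(e^{-\tau})\le\frac35Y.$$
At $t_1$ we have $Y\ge\tau\mu/2>e^{-\nu\tau/2}$. Hence $Y=Z>e^{-\nu\tau/2}$ from $t_1$ on. Then \eqref{mu} gives $\mu(\tau+2|\log\mu|)\ge e^{-\nu\tau/2}/3$. For $\th_1$ small, this implies $\mu\ge e^{-\nu\tau}$, which is the first assertion.

\step3{Sharp speed}
Let $t_*=T$. Constants may now depend on the solution. By \eqref{Y}, $Z\gtrsim\tau^{-4}$. Since $B=\int_\tau^\infty\mu e^{\tau-\tau'}d\tau'$, the number $N=\sup_{\tau'\ge\tau}e^{(\tau-\tau')/2}B(\tau')$ is finite. As $A$ decreases, \eqref{Y} gives $N\le2A^+(\tau)/\tau+4N/\tau$. So $B\les A^+/\tau$, and
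$$\tau^{-4}\les A\les1,\qquad Z=A\big(1+O(1/\tau)\big),\qquad0\le-A_\tau=\mu\les A/\tau.$$
It follows that $\mu|\log\mu|\les A\log\tau/\tau$, and that the range $\tau'\le\tau-1$ contributes $O(A/\tau)$ to $\mathcal K\mu$. The function $\omega=\tau\mu/A-1$ is bounded, and \eqref{mu} becomes
$$\frac34|\omega(\tau)|\le\frac14\sup_{[\tau-1,\tau]}|\omega|+O\Big(\frac{\log\tau}\tau\Big).$$
By iteration, $\omega=O(\log\tau/\tau)$. Since $(\log(\tau A))_\tau=-\omega/\tau$, we get $\tau A=c+O(\log\tau/\tau)$ with $c>0$. Thus $\tau^2\mu=c+O(\log\tau/\tau)$, which is \eqref{law}.\qed

\section{Generic dynamics in corotational symmetry}\label{scorot}

\subsection{Pointwise control of the Bogomolny derivative}

For a corotational solution let
$$q=\pa_ru-\frac{g(u)}r,\qquad F(u)=\int_\pi^uh,\qquad\widetilde V=(1+g')^2-gg'',$$
so that $|q|=2|\db v|$. For $j=1,2$ let
$$L_j=\pa_t-\Delta+\frac{\widetilde V(u)}{r^2}-j\frac{g''(u)q}r.$$
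From \eqref{eq} and \eqref{h},
\be\label{q}
\pa_tu=\pa_rq+\frac{1+g'(u)}rq,\qquad L_1q=0,\qquad\pa_tF(u)=\pa_r(hq)-h'q^2.
\ee
Since $hq=0$ at $r=0$, the last identity shows that a bound for $q$ near $[t_1,t_2]\times\{0\}$ implies
\be\label{flux}
\Big|\int_{t_1}^{t_2}(h(u)q)(t,r)\,dt\Big|\les r.
\ee
This estimate is inherited by limits which converge only away from the origin.

The next lemma replaces the Bochner inequality of \cite{SW}, which needs nonnegative curvature. Let $G(u)=\int_0^ug$ and $k=G/h$. The function $k$ is smooth, even, periodic and positive.

\begin{lemma}[Weighted Bochner inequality]
There is $C_0=C_0(g)\ge1$ such that for $\Phi>0$ and $j=1,2$,
\be\label{sup}
L_j(k(u)\Phi)\ge k(u)\Big[\pa_t\Phi-\Delta\Phi-C_0\frac{(\pa_r\Phi)^2}\Phi-C_0q^2\Phi\Big]+\frac{g^2}{hr^2}\Phi.
\ee
Consequently, for an even integer $N\ge C_0+1$,
\be\label{boch}
(\pa_t-\Delta)(q/k)^N\le NC_0q^2(q/k)^N.
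\ee
\end{lemma}

\begin{proof}
By \eqref{h}, $gk'=g^2/h-(1+g')k$, and hence $\widetilde Vk-g(gk')'=2g^2/h$. Since $|g''|\les|g|$,
$$L_j(k\Phi)=k(\pa_t-\Delta)\Phi+\frac{2g^2}{hr^2}\Phi+O\Big(\Big(\frac{|g|}r+|q|\Big)\big(|q|\Phi+|\pa_r\Phi|\big)\Big).$$
As $h$ is bounded, Young's inequality gives \eqref{sup}. Taking $j=1$ and $\Phi=|q|/k$ where $q\ne0$ gives \eqref{boch}.
\end{proof}

\begin{lemma}[Small dissipation]\label{eps}
Let $E_0,\eta>0$. There is $\e>0$ with the following property. Let $u$ be a smooth solution in $\EE_n$ on $[t_1-2R^2,t_1]$, with energy at most $E_0$. If $\iint_{\CC_R(t_1)}|\pa_tu|^2\le\e$, then $|q|\le\eta/R$ on $\CC_{R/2}(t_1)$.
\end{lemma}

\begin{proof}
Let $R=1$, $t_1=0$, and take a sequence of counterexamples whose dissipation tends to $0$. For each of them, maximize $(1-s)\sup_{\CC_s}|q|$ over $s\in[\frac12,1]$, and choose a point where this supremum of $|q|$ is attained. We translate time to that point and rescale about $r=0$. We get solutions $u_i$ with
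$$|q_i(0,y_i)|=1,\qquad|q_i|\le2\ \text{ on }[-a^2,0]\times[0,y_i+a],\qquad a=\eta/4.$$
By (F3), $|rq|\les1$, so $y_i$ is bounded. Along a subsequence, $u_i$ converges smoothly away from $r=0$ to a stationary solution $\bar u$, with $|\bar q|\le2$.

The quantity $r^2\bar u_r^2-g(\bar u)^2=r\bar q(r\bar q+2g(\bar u))$ is constant, and hence zero. If $\bar q\not\equiv0$, then $\bar u$ is a nonconstant solution of $r\bar u_r=-g(\bar u)$. As $r\to0$, such a solution tends to an odd multiple of $\pi$ with nonzero slope. So $h(\bar u)\bar q\to4\bar u_r(0)\ne0$, which contradicts \eqref{flux}. Therefore $q_i\to0$ boundedly almost everywhere. The mean value inequality for \eqref{boch} now contradicts $|q_i(0,y_i)|=1$.
\end{proof}

\subsection{Structure of a singularity}

Let $\rho=rg(u)/h(u)$, so that $w=\rho/z$ and
\be\label{rho}
\pa_r\rho=-rq/h,\qquad\pa_t\rho=-r\pa_tu/h.
\ee

\begin{lemma}[A priori bounds]\label{struct}
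Let $u_0\in\EE_n$ blow up at $T<\infty$. After possibly changing $u_0$ into $-u_0$, there are $r_0,\th_0>0$ and a neighbourhood of $u_0$ in $\EE_n$ on which the following holds uniformly. For $|t-T|\le\th_0$ within the life span and $r\le r_0$, we have $\l(t):=\rho(t,0)=Q'(0)/\pa_ru(t,0)\in(0,\frac12)$, and
\begin{gather}
|q|+r|\pa_rq|+r|\pa_tu|+r_\l^2|\pa_tq|\les h(u)\sim r^2/r_\l^2,\label{s1}\\
|\l_t|\les1,\qquad|\rho-\l|\les r^2,\qquad|u-Q(r/\l)|\les r,\label{s2}\\
|\pa_tq|\les(\l+r^2)^{-1}.\label{s3}
\end{gather}
Blow up occurs in this time interval exactly when $\l$ tends to $0$.
\end{lemma}

\begin{proof}
\step1{Bound on $q$}
By Lemma \ref{eps}, $q$ is bounded near $(T,0)$. For nearby solutions, $q$ is bounded on a fixed small circle by (F3), and inside it at a time close to $T$ by (F1). The maximum principle for \eqref{boch} propagates such a bound for a time which depends only on its size. So $|q|\le C$ uniformly on a fixed neighbourhood of $(T,0)$, within the life span. Interior estimates for $L_1q=0$ give $r|\pa_rq|+r|\pa_tu|+r^2|\pa_tq|\les1$ there.

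\step2{The level curve}
Take $r_0$ so small that $|rq|<g(\pi/2)/2$. Then $r\pa_ru=g(u)+rq$ is bounded below by a positive constant where $u=\pi/2$. It is negative where $u=-\pi/2$ or $3\pi/2$. Hence, if $u(t,\ell)=\pi/2$, then $|u|<\pi/2$ on $[0,\ell)$ and $\pi/2<u<3\pi/2$ on $(\ell,r_0]$. The point $\ell(t)$ moves with bounded speed, and cannot reach $0$ while the solution is smooth.

If the given solution satisfied $|u|<\pi/2$ near $(T,0)$, comparison with rescalings of $\pm Q$ would give $|u|\les r$. The gradient of the map would then stay bounded. So, after a change of sign, $\ell(t)$ exists near $T$ and $\ell\les T-t$. For $\th_0$ small, nearby solutions have such a curve for $|t-T|\le2\th_0$, with $\ell\les\th_0$. This gives \eqref{s1} for $r\ge\ell$, with $\ell$ in place of $\l$.

\step3{The core}
Fix $t$, and let $\ell=\ell(t)$ and $U(s,y)=u(t+\ell^2s,\ell y)$ on $[-1,0]\times[0,4]$. Write
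\be\label{U}
\pa_yU=g(U)/y+y^2P,\qquad|y^2P|\les\ell.
\ee
There is $a\in(0,1)$ with $g(U)\ge aU$ on $[0,\pi/2]$. Integrating \eqref{U} inwards from the level curve gives $|U|\les y^a$. By \eqref{q},
$$\pa_sP=\Delta_{\R^6}P+\Big[\frac{4-\widetilde V(U)}{y^2}+g''(U)yP\Big]P.$$
The potential is $O(y^{2a-2})$, so it is bounded in $L^p_{loc}(\R^6)$ for some $p>3$. Also $P=O(\ell)$ in $L^2_{loc}(\R^6)$. The local maximum estimate \cite{LSU} gives $|P|\les\ell$ on a smaller cylinder.

Now \eqref{U} reads $\pa_y(U/y)=O(y^{2a-1})U/y+O(\ell)$. Gronwall's lemma from the level curve gives $U/y\sim1$, and so $\l\sim\ell$. By \eqref{4d}, $U/y$ is uniformly smooth. Schauder estimates then give $|\pa_yP|+|\pa_sP|\les\ell$. This proves \eqref{s1}.

Estimate \eqref{s2} follows from \eqref{s1} and \eqref{rho}, because the inverse of $g/h$ on $(0,2\pi)$ is Lipschitz. It gives $|\nabla v|\les\l/r_\l^2+1$, and hence the blow up criterion.

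\step4{Proof of \eqref{s3}}
By \eqref{s1}, it suffices to consider the region $Br^2\le\l/(8C_0)$, with $B$ a large constant. There $\rho\sim\l$. We differentiate $L_1q=0$ in time, and use $|\widetilde V'(u)|\les|g|=h|\rho|/r$:
$$|L_2\pa_tq|=\Big|\frac{\widetilde V'(u)q}{r^2}-\frac{g'''(u)q^2}r\Big||\pa_tu|\les\frac{h\l}{r^4}\les\frac1\l\frac{g^2}{hr^2}.$$
Let $\Phi=\l^{-1}-Br^2\l^{-2}\ge1/(2\l)$. Then $-\Delta\Phi=4B\l^{-2}$ and $C_0(\pa_r\Phi)^2/\Phi\le B\l^{-2}$. Moreover $|\pa_t\Phi|+q^2\Phi\les\l^{-2}$, independently of $B$. For $B$ large, \eqref{sup} shows that a multiple of $k\Phi$ is a barrier for $\pm\pa_tq$. By \eqref{s1}, a large multiple dominates $|\pa_tq|$ at $r=0$ and on the lateral boundary. It also does so at $t=T-\th_0$, where $\l$ is bounded below. The maximum principle gives \eqref{s3}.
\end{proof}

By Lemma \ref{struct}, every corotational singularity satisfies \eqref{M}, with $t_*=T$ and $\xi=w_0=0$. Proposition \ref{trap} therefore gives an alternative. Either \eqref{law} holds, and we call the singularity \emph{nondegenerate}, or
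\be\label{deg}
\l(t)\le(T-t)^{1+\nu/2}\quad\text{for $t$ near }T.
\ee

\subsection{Instability of degenerate singularities}

\begin{proposition}\label{inst}
Let $u_0$ be as in Lemma \ref{struct}, with the sign chosen there, and let $0\le\varphi\in\CC_c^\infty(0,\infty)$ be nonzero. For almost every small $\e>0$, the solution $u^\e$ with datum $u_0+\e\varphi$ has a nondegenerate finite time singularity.
\end{proposition}

\begin{proof}
\step1{Reduction}
By comparison, $\l^\e(t)$ is nonincreasing in $\e$. By Lemma \ref{struct}, so is the life span $T(\e)$, for small $\e\ge0$. We shall prove that for every $\kappa\in(0,\frac12)$ and all small $\e>0$,
\be\label{trans}
\e\les_\kappa\l^0(T(\e))^{1-2\kappa}.
\ee
Suppose that $u^{\e_1}$ satisfies \eqref{deg}. Applying \eqref{trans} to it with $\kappa$ small gives $(T(\e_1)-T(\e_1+\e))/\e\to+\infty$. A monotone function is differentiable almost everywhere, so the proposition follows.

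By \eqref{sep} and the monotonicity of the life span, it is enough to prove \eqref{trans} for a family $u^0(T/2)+\e\varphi_1$ with $\varphi_1$ of the same kind as $\varphi$. We may thus assume that $u^\e$ is smooth in $\e$. The strong maximum principle gives $\pa_\e u^\e>0$ for $r>0$ at later times.

\step2{The linearized flow}
Let
$$m=h(u)\pa_\e u,\qquad j=\pa_rm-\frac{1+2g'(u)}rm,\qquad p=\frac{2h'q}h,\qquad\Pi=\int_0^rp\,dr'.$$
By \eqref{h}, $\pa_\e(hq)=j$ and $h\pa_\e q=j-pm/2$. Differentiating the last identity of \eqref{q} in $\e$ gives
$$\pa_tm=\pa_rj-pj+\Big(\frac{p^2}2-\frac{h''q^2}h\Big)m.$$
By \eqref{s1}, $p$ and the last coefficient are bounded. Next, $|(h'/h)'|\les1/h$ and $|h'/h|\les(\l+r^2)/r$. So \eqref{s1} and \eqref{s3} yield
$$|\pa_tp|\les\frac r{r_\l^2}+\frac{\l+r^2}r\min\Big(\frac1{\l+r^2},\frac{r^2}{\l^4}\Big),\qquad|\pa_t\Pi|\les|\log\l|.$$
For a $\CC^2$ function $\zeta\ge0$ supported in $r<r_0$, the integral $\mathcal J=\int e^{-\Pi}m\zeta\,dr$ therefore satisfies
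\be\label{J}
\frac{d\mathcal J}{dt}\ge\int e^{-\Pi}m\Big[\pa_t\zeta+\pa_r^2\zeta+\frac{\beta-1}r\pa_r\zeta\Big]dr-C|\log\l|\,\mathcal J,
\ee
where $\beta=2(1+g'(u))-rp=O(\l^2/r_\l^2+r)$.

\step3{A shrinking weight}
Fix a small $\gamma\in(0,\frac16)$, and then $t_1$ close to $T$. Take $\e$ so small that $\l^\e(t_1)\ge\l^0(t_1)/2$. Let $s\in[t_1,T(\e))$ and $0<\sigma\les T-t_1$ be such that
\be\label{floor}
\l^\e(s)\le\sigma,\qquad\l^\e\ge\sigma/2\ \text{ on }[t_1,s].
\ee
For $t_1\le t\le s$, put
$$R^2=s-t+\sigma,\qquad\omega=(r/R)^\gamma,\qquad y=(r/R)^{2+\gamma},\qquad\zeta=(1-y)_+^3.$$
By \eqref{s2}, $\l\les R^2\les T-t_1$. So $|\beta|\omega\les R^\gamma$ for $r\le R$, and we may assume $|\beta|\omega\le\gamma$. For $r\le R$, the bracket in \eqref{J} equals
$$\frac{3(2+\gamma)(1-y)}{R^2}\Big\{2(2+\gamma)y\omega-(1-y)\Big(\frac y2+(\gamma+\beta)\omega\Big)\Big\}.$$
We have $\omega\ge y$. We also have $2y\omega\ge y/2-\gamma$, since $\omega\le1/4$ implies $y\le4^{-2/\gamma}\le\gamma$. So the expression in braces is at least $2y^2-3\gamma$, which is positive for $y\ge1/2$. The bracket is thus at least $-108\gamma\zeta/R^2$, and
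$$\mathcal J(s)\ge\mathcal J(t_1)\,\sigma^{108\gamma+C(T-t_1)}.$$
We choose $\gamma$ and $t_1$ so that the exponent is at most $\kappa$. Since $R(t_1)^2\gtrsim\l^0(t_1)$, the number $\mathcal J(t_1)$ is bounded below independently of $\e,s,\sigma$. Hence, under \eqref{floor},
\be\label{dF}
\pa_\e\int_0^{\sqrt\sigma}F(u^\e(s,r))\,dr\gtrsim\sigma^\kappa,\qquad\int_0^{\sqrt\sigma}|F(u^\e(s,r))|\,dr\les\sigma|\log\sigma|.
\ee
The second bound comes from \eqref{s2}.

\step4{Summation}
Let $\bar\e>0$ be small and $t_1<t_2<T(\bar\e)$. The function $\Lambda(\e)=\min_{[t_1,t_2]}\l^\e$ is continuous, positive and nonincreasing on $[0,\bar\e]$. Divide $[0,\bar\e]$ into consecutive intervals $I_i$, $i\ge0$, on which $\Lambda$ starts from $\sigma_i=2^{-i}\Lambda(0)$ and stays at least $\sigma_i/2$. Let $s_i$ be a time where the minimum is attained for the left end point of $I_i$. Then \eqref{floor} holds on $I_i$ with $(s_i,\sigma_i)$, and \eqref{dF} gives $|I_i|\les\sigma_i^{1-2\kappa}$. Summing, $\bar\e\les\l^0(t_2)^{1-2\kappa}$. We let $t_2\to T(\bar\e)$ and obtain \eqref{trans}.
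\end{proof}

\subsection{Instability of global solutions}

\begin{proposition}\label{far}
Let $u_0\in\EE_n$, $n\ne0$, generate a global solution. Then $n=\pm1$. If $0\le\varphi\in\CC_c^\infty(0,\infty)$ is nonzero and small in $\mathcal H$, then $u_0+n\varphi(\cdot/R)$ blows up in finite time for all large $R$.
\end{proposition}

\begin{proof}
\step1{The limit of the energy}
For the round sphere this step is contained in \cite{K}. By \eqref{en}, for $t>t_1$,
$$E(u(t);r\ge R)\le E(u(t_1);r\ge R/2)+C\frac{\sqrt t}R\Big(\int_{t_1}^\infty\|\pa_tu\|_{L^2}^2\Big)^{1/2}.$$
So the energy in $r\ge a\sqrt t$ tends to $0$ for every $a>0$. By Lemma \ref{eps}, $q=o(t^{-1/2})$ on $r\le\sqrt t/4$. Hence $\int q^2r\,dr\to0$. On the other hand,
$$|n|E(Q)\le2\int_0^\infty|g(u)\pa_ru|\,dr\le E(u)=\int_0^\infty q^2r\,dr+2G(n\pi),$$
and $2G(n\pi)\le2G(\pi)=E(Q)$. Thus $|n|=1$ and $E(u(t))\to E(Q)$. By symmetry we take $n=1$.

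\step2{Large scale limit}
Let $\e>0$ be small, and choose $t_1$ with $E(u(t_1))<E(Q)+\e$. Let $u^R$ be the perturbed solution. The norm of $\mathcal H$ is scale invariant. So for $\varphi$ small, (F1) gives $E(u^R(t_1))<E(Q)+\e$ for all $R$.

Assume that $u^R$ is global along a sequence $R\to\infty$. After $t_1$, its total dissipation is $O(\e)$, and the energy inequality above gives $u^R<3\pi/2$. Along a subsequence, $u^R(R^2t,Rr)$ converges smoothly for $t,r>0$ to a finite energy solution $\bar u$. By Lemma \ref{eps}, $|\bar q|\le1$ on $\CC_{1/2}(3)$, and \eqref{flux} holds there.

By step 1, $u(R^2t,Rr)\to\pi$. So \eqref{sep}, applied to the rescaled solutions, gives $\bar u\ge\pi+\psi$. By the strong maximum principle, $\pi<\bar u\le3\pi/2$.

\step3{The flux at the origin}
On $\CC_{1/2}(3)$ we have $\bar u(t,0^+)=\pi$, by finiteness of the energy, and $\pa_r\bar u\le\bar q\le1$. So $V=(\bar u-\pi)/r$ is a bounded positive solution of a heat equation with bounded potential in a punctured ball of $\R^4$. It extends across the origin, is $\CC^1$ in space, and $V(t,0)>0$ by the strong maximum principle. Hence $h(\bar u)\bar q\to4V(t,0)>0$ as $r\to0$. This contradicts \eqref{flux}.
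\end{proof}

\section{The trapped regime without rotational symmetry}\label{strap}

We fix a corotational solution with a nondegenerate singularity at time $T_0$, and call $\l_0$ its scale. We choose the sign as in Lemma \ref{struct}. This is harmless, since the isometry $w\mapsto-w$ preserves $\mathcal X$. We consider solutions $v$ with nearby data in $\mathcal X$, and call $T_v$ their life span. Let $\delta_1=\delta/4$.

\subsection{Geometrical decomposition}

\begin{lemma}\label{decomp}
There are $r_0,\th_0>0$ and a neighbourhood of the datum in $\mathcal X$ on which the following holds uniformly, for $|t-T_0|\le\th_0$ and $t<T_v$. There are smooth real functions $\xi(t)$ and $\l(t)>0$, and numbers $|a(t)|\le2$, such that $w(t,\xi(t))=\infty$ and, for $r=|z-\xi|\le r_0$ and $j\ge0$,
\begin{gather}
r_\l^j|\nabla^j(v-W^t)|\les_jr_\l^{1-\delta_1},\qquad|\db v|+r_\l|\pa_tv|\les r_\l^{-\delta_1},\label{d1}\\
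|\xi_t|+|\l_t|\les\l^{-\delta_1}.\label{d2}
\end{gather}
Here $W^t$ is the map with coordinate $a(t)+\l/(z-\xi)$. On $r\ge r_0$, $\nabla v$ is bounded in $L^\infty$ and $\nabla^2v$ in $L^2$. Finally, $\l\to\l_0$ locally uniformly on $[T_0-\th_0,T_0)$ as the data converge.
\end{lemma}

\begin{proof}
\step1{Preliminary bounds}
For the corotational solution, $\db v$ is bounded near $(T_0,0)$. By (F1) and \eqref{enb}, nearby solutions have small antiholomorphic energy in a fixed small ball, for $t$ near $T_0$. By Lemma \ref{morrey}, the bound \eqref{mor} holds uniformly on all small cylinders near $(T_0,0)$.

Fix a small $r_1$, and then $\eta\ll r_1$. By (F1), \eqref{en} and (F2), nearby solutions are uniformly smooth on $|z|\ge\eta$ for $t$ near $T_0$. Summing (F2) over a covering bounds $\nabla^2v$ in $L^2$ there. By \eqref{s2}, we may choose $\th_0$ and the neighbourhood so that $|w|\le\frac12$ on $\eta\le|z|\le r_1$. By homotopy, $v(t)$ has degree one over $w=\infty$ on $B_{r_1}$. In particular $w(t,\xi)=\infty$ for some $|\xi|<\eta$. The constants below do not depend on $\eta$.

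\step2{Factorization}
We use the similarity principle, as in \cite[Section 2.3]{MS}. Fix $t$. The Lie algebra $\mathfrak{sl}_2(\mathbb C)$ acts on $M$ by holomorphic vector fields, which span every tangent space. So there is a smooth matrix $\mathsf A(z)\in\mathfrak{sl}_2(\mathbb C)$, with $|\mathsf A|\les|\db v|$, whose vector field at $v(z)$ is $w_{\bar z}\pa_w$. By \eqref{mor}, $\int_{B_R(x)}|\mathsf A|\les R^{2-\delta_1}$. For $r_1$ small, the equation
$$\mathsf M=\mathrm{Id}+\frac1{\pi z}*(\mathbf 1_{B_{r_1}}\mathsf A\mathsf M)$$
is therefore solved by contraction in $L^\infty$. The solution satisfies $|\mathsf M-\mathrm{Id}|\les r_1^{1-\delta_1}$ and is bounded in $\CC^{1-\delta_1}$. Multiplying on the right by a constant matrix, we arrange $\mathsf M(\xi)=\mathrm{Id}$.

Since $\pa_{\bar z}\mathsf M=\mathsf A\mathsf M$, the function $\Phi=\mathsf M^{-1}\cdot w$, defined by the M\"obius action, is meromorphic in $B_{r_1}$. It satisfies $|\Phi|\le1$ for $|z|\ge\eta$ and has degree one, so its only pole is simple and lies at $\xi$. Thus
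\be\label{fact}
w=\mathsf M(z)\cdot\Big(\frac m{z-\xi}+\Psi(z)\Big),\qquad0<|m|\le\eta,\quad|\Psi|\le2,
\ee
with $\Psi$ holomorphic. Let $a=\Psi(\xi)$ and $r_0=r_1/4$. For $r\le r_0$, the distance from $v$ to the map $a+m/(z-\xi)$ is $O(r^{1-\delta_1})$.

\step3{Derivatives}
Let $s=r+|m|$. By \eqref{fact}, $v(t)$ has small oscillation on the ball of radius $cs$ around $z$, for $c$ small. Writing the area form locally as an exact form and integrating by parts, we see that $\int\chi^2J$ is small, for a cut off $\chi$ adapted to this ball. With \eqref{mor}, the local energy is small at time $t$. By \eqref{en} and \eqref{mor}, it is small on a whole cylinder of size comparable to $s$. So (F2) gives $|\nabla^jv|\les s^{-j}$ there.

We work in the chart $w$ or $1/w$. The linear equation for $w_{\bar z}$, together with \eqref{mor} and \eqref{w}, gives
\be\label{der}
|\nabla^jw_{\bar z}|+s|\nabla^j\pa_tw|\les s^{-j-\delta_1}.
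\ee
Interior estimates for $\pa_{\bar z}$ now give \eqref{d1}, with $m$ in place of $\l$ and $s$ in place of $r_\l$.

\step4{The parameters}
By step 2, any preimage of $\infty$ in $B_{r_1}$ satisfies $r\ll|m|$. In that region the differential of $1/w$ is close to multiplication by $1/m$, so $1/w$ is injective. Hence $\xi$ is unique, and it is smooth in $t$ by the implicit function theorem. Define
$$\l^{-1}=\pa_z(1/w)(t,\xi).$$
Then $\l=m(1+O(|m|^{1-\delta_1}))$, so we may replace $m$ by $\l$ in \eqref{d1}. Differentiating the definitions of $\xi$ and $\l$ and using \eqref{der} gives \eqref{d2}. Since $w(t,\bar z)=\overline{w(t,z)}$, both $\xi$ and $\l$ are real. For corotational maps, $\xi=0$ and $\l=\rho(t,0)$. So $\l\to\l_0$ by (F1), and $\l$ stays positive by continuity in time.
\end{proof}

By \eqref{d2}, $\l^{1+\delta_1}$ is uniformly Lipschitz. If $T_v<T_0+\th_0$, it follows from \eqref{d1} and (F1) that $\l(t)\to0$ as $t\to T_v$.

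\subsection{Closing the bootstrap}

\begin{proposition}\label{boot}
For all data in a neighbourhood in $\mathcal X$, the life span $T_v$ is finite and \eqref{law} holds.
\end{proposition}

\begin{proof}
Let $t_0=T_0-\th_0$. Decreasing $\th_0$, we may assume
\be\label{ref}
2(T_0-t)^{1+\nu/2}<\l_0(t)<T_0-t\quad\text{on }[t_0,T_0).
\ee
Let $\sigma>0$ be small; the neighbourhood is chosen after $\sigma$. For $T_0-\sigma\le t_*<\min(T_v,T_0+\sigma)$, put $T=t_*+\l(t_*)$ and $\th=T-t$. By \eqref{ref} and the Lipschitz bound, $|T-T_0|\les\sqrt\sigma$. The bootstrap assumption is
\be\label{BS}
\l(t)\ge\th^2\quad\text{on }[t_0,t_*].
\ee
By \eqref{ref}, it holds for $t_*=T_0-\sigma$ when the data are close enough.

\step1{Verification of \eqref{M}}
Assume \eqref{BS}. By \eqref{d2}, $|\xi_t|+|\l_t|\les\th^{-\delta/2}$. So for $t\le t'\le t_*$,
$$\l(t')+|\xi(t')-\xi(t)|\les\th(t)^{1-\delta/2}.$$
Apply \eqref{d1} at the fixed point $z=\xi(t)+\sqrt{\th(t)}$. It gives $w(t',z)=a(t')+O(\th(t)^{(1-\delta)/2})$ and $|\pa_tw(t',z)|\les\th(t)^{-(1+\delta)/2}$. Hence
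\be\label{a}
|a(t)-a(t')|\les\th(t)^{(1-\delta)/2}.
\ee
Let $w_0=a(t_*)$, and let $W$ be as in section \ref{smod}. Then
\be\label{vW}
r_\l^j|\nabla^j(v-W)|\les_jd^{1-\delta}.
\ee
Moreover $v=W$ at $\xi$, and both gradients are $O(1/\l)$. So $D\les r/\l\le r/\th^2$. After decreasing $r_0$ and $\th_0$ once, all the assumptions of section \ref{smod} hold, with constants independent of $v$, $t_*$ and $\sigma$.

\step2{Improvement of \eqref{BS}}
Let $\th_1<\th_0$ be given by Proposition \ref{trap}, and let $t_1=T_0-\th_1/2$. For $\sigma$ small and close enough data, $T-t_1\le\th_1$, and \eqref{ref} gives $\l\ge\th^{1+\nu/2}$ on $[t_0,t_1]$. By Proposition \ref{trap}, $\l\ge\th^{1+\nu}$ on $[t_0,t_*]$. This improves \eqref{BS} strictly. By continuity, \eqref{BS} holds for all admissible $t_*$.

\step3{Blow up}
If $T_v\ge T_0+\sigma$, we let $t_*\to T_0+\sigma$ and get $\l\ge\sigma^2$ on $[t_0,T_0]$. For close enough data this is false at $t=T_0-\sigma^2$, by \eqref{ref}. So $T_v<T_0+\sigma$, and $\l\to0$ at $T_v$. Letting $t_*\to T_v$, we obtain \eqref{BS} and the bounds of step 1 with $T=t_*=T_v$. Here $w_0=\lim a(t)$, which exists by \eqref{a}. Proposition \ref{trap} now gives \eqref{law}.
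\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\mathcal O$ be the union of the open neighbourhoods given by Proposition \ref{boot}, over all corotational data with a nondegenerate singularity. It is open in $\mathcal X$, and (ii) holds on it.

\step1{Density}
Let $u_0\in\EE_n$, $n\ne0$. If its solution is global, Proposition \ref{far} gives arbitrarily close data which blow up. By Proposition \ref{inst}, every datum which blows up is a limit of data in $\mathcal O\cap\EE_n$.

\step2{Strong convergence}
Let $v_0\in\mathcal O$ and $T=T_v$. The bound on $\xi_t$ shows that $\xi(t)$ has a limit $x_0$. Let $\mathcal Q^*$ be the map with coordinate $w_0+1/z$, so that $W=\mathcal Q^*((\cdot-\xi)/\l)$. For corotational data, $\xi=w_0=0$.

Outside any ball $B_R(x_0)$, $\nabla^2v$ is bounded in $L^2$ near $T$, and $\pa_tv\in L^2_{t,x}$. So $v(t)$ converges there in $\dot H^1$ to a map $v^*$ with $\nabla^2v^*\in L^2(|x-x_0|>R)$, while $\nabla W\to0$ in $L^2$. Inside the ball, \eqref{vW} and \eqref{law} give
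$$\int_{B_R(x_0)}|\nabla(v-W)|^2\les R^{2-2\delta}+\th^{1-\delta}|\log\th|.$$
Letting $t\to T$ and then $R\to0$ proves \eqref{conv}.

\step3{Regularity of the profile}
Let $X:M\to\mathbb C$ be a smooth function, equal to a multiple of $w-w_0$ near $w_0$, such that the form $\beta=\alpha_0-dX$ vanishes at $w_0$. By \eqref{div},
\be\label{X}
(\pa_t-\Delta)X(v)=4\pa_zS_1+S_2,\qquad S_1=\beta(\pa_{\bar z}v),\quad S_2=-\beta(\pa_tv)+O(|\db v|^2).
\ee
By \eqref{vW}, $\mathrm{dist}(v,w_0)+r_\l|\nabla v|\les\l/r_\l+d^{1-\delta}$. Hence $|S_1|\les\l^2/r_\l^3+d^{2-2\delta}/r_\l$. With \eqref{law} and \eqref{M}, for small $R$,
\be\label{S}
\iint_{d\le R}|S_1|\les\frac{R^4}{|\log R|^2},\qquad\iint_{d\le R}|S_2|\les R^{4-C\delta}.
\ee

Let $|x-x_0|=R$. We compute $\nabla^2[X(v)](t,x)$ by Duhamel's formula, with a fixed spatial cut off, and let $t\to T$. The cut off and the initial time contribute $O(1)$. Split the second derivative of the heat kernel smoothly into two parts.

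The first part is supported within parabolic distance $R/4$ of $(T,x)$. There $(\pa_t-\Delta)X(v)$ is a quadratic form in $\nabla v$, and $|\nabla^jv|\les R^{1-j-\delta}$ for $j\ge1$ by \eqref{vW}. Two integrations by parts bound this contribution by $R^{-2\delta}$.

The second part is $O((R+d)^{-4})$, and its gradient is $O((R+d)^{-5})$. We use \eqref{X}, move $\pa_z$ onto the kernel, and sum \eqref{S} over dyadic values of $R+d$. The result is $O(R^{-1}|\log R|^{-2})$.

Since $X$ is a chart near $w_0$, this proves \eqref{reg}. The right side of \eqref{reg} is square integrable near $x_0$, so $v^*\in\dot H^2$. The proof of Theorem \ref{main} is complete.\qed

\end{document}
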